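\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\LTL}{\textbf{LTL}}
\newcommand{\PCTL}{\textbf{PCTL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\X}{{\circ}}
\newcommand{\U}{\mathbin{\mathcal{U}}}
\newcommand{\pr}[1]{\mathsf{#1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Enc}{\mathbf{E}}

\begin{document}

\title{Model checking linear dynamical systems is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The paper concerns temporal properties of the orbit of one rational vector under one rational matrix, observed through polynomial inequalities. We show that such properties are undecidable. Indeed, there is a single system of dimension $28$, with fixed predicates, for which the set of true \LTL\ formulas is not recursive. The proof uses thin, slowly turning targets on a torus to force sequences of times into arithmetic progression, and thereby to test whether a real number is close to an integer. We then deduce that there is an integer linear recurrence sequence whose sign pattern has an undecidable first-order theory, a finite Markov chain whose trajectory of distributions has an undecidable \LTL\ theory, and a probabilistic one-counter automaton for which \PCTL\ model checking is undecidable.
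\end{abstract}

\section{Introduction}

Two questions lie behind this paper. One belongs to logic. A rational matrix $M$ and a rational vector $x$ determine an orbit $x, Mx, M^2x,\dots$. A finite list of polynomial inequalities turns the orbit into an infinite word, whose $n$th letter records the inequalities that hold at $M^nx$. Can one decide whether this word satisfies a given formula of linear temporal logic (\LTL), or of monadic second-order logic? This is the \emph{model-checking problem for linear dynamical systems}, surveyed in~\cite{KKOW22}. It contains the Skolem and Positivity problems, and it is decidable under various restrictions. It is also known that a general algorithm would entail major advances in number theory~\cite{OW14}. To our knowledge, the decidability of the problem itself has remained open.

The other question comes from probabilistic verification. For the logic \PCTL, model checking is decidable on finite Markov chains and undecidable on probabilistic pushdown automata~\cite{BBFK14}, although the qualitative fragment remains decidable there~\cite{EKM06}. Between these models lie the probabilistic one-counter automata, which are essentially the quasi-birth-death processes of queueing theory~\cite{EWY10}. The undecidability proof for pushdown automata stores words on the stack, and so leaves open what happens with a counter.

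The connection between the two questions resembles an idea of Mio and Simpson~\cite{MS}. In their {\L}ukasiewicz $\mu$-calculus, the exact comparison of a real value with a constant is a definable operation, the \emph{threshold modality}. With it they take \PCTL\ apart into real-valued fixed points, thresholds, and ordinary Boolean fixed points. Similar layers appear in a system with a counter. There, a linear fixed-point equation defines a linear recurrence sequence, a threshold extracts its sign, and the Boolean fixed points express temporal properties of the resulting word. What has to be understood is how much a single layer of thresholds can pass from the linear level to the Boolean one.

Our first and main contribution is to show that it can pass on every Diophantine problem. For each recursively enumerable set we construct one linear dynamical system, with fixed predicates, to whose \LTL\ theory the set reduces. Hence the model-checking problem is undecidable, unconditionally, and even when only the formula varies. Since thresholds are exact, they can detect visits to extremely thin convex sets. We use Baker's theorem to show that visits which are close together in time lie on a line. A line cannot leave a convex set and come back, which is also the reason that the evaluation algorithm of~\cite{MS} terminates. Here this fact forces the visits to be equally spaced, and equal spacing allows a formula to count. The number-theoretic part of the argument has no counterpart in~\cite{MS}.

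Our second contribution is to carry the result to probabilistic systems. We obtain undecidability for the \LTL\ properties of the trajectory of a finite Markov chain, which is the exact version of a problem solved approximately in~\cite{AAGT15}. We then answer the question about \PCTL, using a fixed one-counter automaton and formulas with just one quantitative subformula.

We do not settle the Skolem or Positivity problems. These ask about a single moment of time, whereas our formulas depend on relating many moments to each other.

\section{Thresholds over linear dynamical systems}
\label{sec:lds}

\begin{definition}
A \emph{linear dynamical system} of dimension $m$ is a pair $(M,x)$ with $M\in\mathbb{Q}^{m\times m}$ and $x\in\mathbb{Q}^m$. A \emph{predicate} is a subset of $\mathbb{R}^m$ defined by a Boolean combination of inequalities $f>0$, where each $f$ is a polynomial with integer coefficients. A predicate \emph{holds at time} $n\in\mathbb{N}$ if it contains $M^nx$.
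\end{definition}

By Tarski's quantifier elimination~\cite{Tarski}, every subset of $\mathbb{R}^m$ that is first-order definable in the ordered field of reals, with rational parameters, is a predicate.

The formulas of \LTL\ over a finite set of predicates $p$ are given by
\[
\phi \, ::= \, \mathrm{true} \mid p \mid \neg\phi \mid \phi\vee\phi \mid \X\phi \mid \phi\U\phi \enspace .
\]
The formula $\X\phi$ holds at time $n$ if $\phi$ holds at $n+1$. The formula $\phi\U\psi$ holds at $n$ if $\psi$ holds at some $n'\geq n$ and $\phi$ holds at all times in $[n,n')$. We write $\pr{F}\phi$ for $\mathrm{true}\U\phi$ and $\pr{G}\phi$ for $\neg\pr{F}\neg\phi$. The \emph{\LTL\ theory} of a system, with given predicates, is the set of formulas that hold at time $0$.

Two general decidability results are known, both for all $\omega$-regular properties of the relevant kind. The first allows any matrix, but requires each predicate to have dimension at most one or to lie in a three-dimensional subspace~\cite{KLOPVWW22}. The second allows any predicates, but requires a diagonalisable matrix and a prefix-independent property~\cite{AKKOW21,KKOW22}. The following theorem, proved in Section~\ref{sec:counting}, shows that some restriction is necessary.

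\begin{theorem}
\label{thm:main}
Let $\Gamma$ be a recursively enumerable set of positive integers. There are a linear dynamical system of dimension $28$, a finite set of predicates, and a computable sequence $\Phi_1,\Phi_2,\dots$ of \LTL\ formulas over these predicates, such that $\Phi_e$ holds at time $0$ if and only if $e\in\Gamma$. In particular, some linear dynamical system has an undecidable \LTL\ theory.
\end{theorem}

We first observe that the predicates can be replaced by a single threshold. A \emph{linear recurrence sequence} is a sequence of rationals satisfying an equation $u_{n+r}=c_{r-1}u_{n+r-1}+\dots+c_0u_n$, with rational coefficients, for all $n$. Its \emph{sign theory} is the set of \LTL\ formulas, in one letter $p$, that hold at time $0$ when $p$ is interpreted as $\{n\mid u_n>0\}$.

\begin{proposition}
\label{prop:lrs}
The \LTL\ theory of a linear dynamical system with finitely many predicates reduces to the sign theory of an integer linear recurrence sequence $u$ with $u_0=0$.
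\end{proposition}

\begin{proof}
Boolean connectives can be moved into the formula, so we may assume that the predicates are $f_1>0,\dots,f_s>0$. The monomials of bounded degree in the entries of $M^{n+1}x$ are fixed linear combinations of those in the entries of $M^nx$. By the Cayley--Hamilton theorem, the sequences $u^{(i)}_n=f_i(M^nx)$ and the constant sequences therefore satisfy a common recurrence, with characteristic polynomial $\chi(X)$ say. Let $u$ be the concatenation, for $n=0,1,2,\dots$, of the blocks
\[
0,\ 1,\ 1,\ 0,\ u^{(1)}_n,\ 0,\ u^{(2)}_n,\ \dots,\ 0,\ u^{(s)}_n
\]
of length $\ell=2s+3$. It satisfies the recurrence with characteristic polynomial $\chi(X^\ell)$. Multiplying $u_n$ by $c^{n+1}$, for a positive common denominator $c$ of the coefficients and initial values, makes it integral without changing signs.

The formula $\kappa=p\wedge\X p$ holds exactly at the positions $\ell n+1$. Translate the predicate $f_i>0$ to $\X^{2i+1}p$, the operator $\X$ to $\X^\ell$, and $\phi\U\psi$ to $(\kappa\to\phi')\U(\kappa\wedge\psi')$, where primes denote translations. By induction, $\phi$ holds at time $n$ if and only if $\phi'$ holds at position $\ell n+1$. Thus $\phi\mapsto\X\phi'$ is a reduction.
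\end{proof}

Since \LTL\ translates effectively into first-order logic, Theorem~\ref{thm:main} and Proposition~\ref{prop:lrs} give:

\begin{corollary}
\label{cor:lrs}
There is an integer linear recurrence sequence $u$, with $u_0=0$, whose sign theory is undecidable. The first-order theory of $(\mathbb{N},<,\{n\mid u_n>0\})$ is then undecidable, and so is its monadic second-order theory.
\end{corollary}

In dimension three model checking is decidable, by the first result quoted above.

\begin{question}
What is the least dimension of a linear dynamical system with an undecidable \LTL\ theory?
\end{question}

\section{Counting with rotations}
\label{sec:counting}

We use Matiyasevich's theorem in its nine-unknowns form~\cite{Mat70,Jones82}. For every recursively enumerable set $\Gamma$ of positive integers there is a polynomial $P\in\mathbb{Z}[x_1,\dots,x_k]$, with $k=10$, such that
\begin{equation}
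\label{eq:dioph}
e\in\Gamma \quad\Longleftrightarrow\quad P(e,a_2,\dots,a_k)=0 \text{ for some positive integers } a_2,\dots,a_k \enspace .
\end{equation}
Fix such a $P$, and an integer $g\geq1$ bounding its degree. The construction works for any $k$, and produces a system of dimension $2k+8$.

\subsection{Motivating the construction}

The system consists of the time $n$ together with several independent rotations. Knowing $n$, a predicate can refer to a scale $\eps=n^{-1/R}$, which for large $R$ decreases very slowly. We regard the angles of $k$ of the rotations, measured in units of $\eps^2$, as the arguments of $P$. The orbit comes close to every tuple of arguments, and a predicate can test whether $|P|\leq\frac12$ there. The difficulty is to test that the arguments are close to \emph{integers}.

Suppose that a formula could recognise an arithmetic progression of times $n_0,n_1,\dots,n_r$. Along it, each angle changes by a constant step. If an angle is close to $1$ unit at time $n_{r-1}$ and close to $0$ at time $n_r$, then it was close to $r$ units at time $n_0$. This is the test we need.

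Progressions are produced by two further rotations, with angles $x$ and $y$, and by a very thin tube around a short piece of the line $y=\eps x$. Normally the orbit visits the tube very rarely. However, the tube turns as $\eps$ decreases. From time to time it points almost exactly along the displacement made by the orbit in $q$ steps, for some comparatively small $q$. One visit is then followed by others, $q$ steps apart. Conversely, we shall see that visits in quick succession are always equally spaced. A last rotation serves as a clock, by which a formula can tell that the succession is quick.

\subsection{The rotations}

For a real $x$, let $\ang{x}$ be its representative modulo $2\pi$ in $(-\pi,\pi]$, and let $\|x\|=|\ang{x}|$.

Put $d=k+3$. Choose $d$ distinct primes congruent to $1$ modulo $4$, factor them as $\xi_j\overline{\xi_j}$ in $\mathbb{Z}[i]$, and write
\[
\gamma_j=\xi_j/\overline{\xi_j}=e^{i\theta_j}, \qquad \theta_j\in(-\pi,\pi] \enspace .
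\]
The $\gamma_j$ have rational real and imaginary parts. By unique factorisation in $\mathbb{Z}[i]$, they are multiplicatively independent. We name the last three angles $\alpha=\theta_{k+1}$, $\beta=\theta_{k+2}$ and $\tau=\theta_{k+3}$.

We use Baker's theorem in the following form~\cite[Theorem~3.1]{Baker}. Given logarithms $\lambda_0,\dots,\lambda_d$ of non-zero algebraic numbers, there is a constant $c$ such that, for all $H\geq2$ and all integers $b_j$ with $|b_j|\leq H$, the sum $\sum_j b_j\lambda_j$ is either zero or of modulus at least $H^{-c}$.

\begin{lemma}
\label{lem:baker}
There is a positive integer $C$ such that $\|b_1\theta_1+\dots+b_d\theta_d\|\geq H^{-C}$ whenever $H\geq2$ and the $b_j$ are integers with $0<\sum_j|b_j|\leq H$.
\end{lemma}

\begin{proof}
The left-hand side is the modulus of $2b_0\cdot i\pi+\sum_j b_j\cdot i\theta_j$, for an integer $b_0$ with $|b_0|\leq H$. This is a linear form in logarithms of $-1,\gamma_1,\dots,\gamma_d$, and it is non-zero by multiplicative independence. Its modulus is thus at least $(2H)^{-c}\geq H^{-2c}$.
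\end{proof}

The next lemma is a standard consequence, a quantitative form of Kronecker's theorem. Put $D=4C+3d+2$.

\begin{lemma}
\label{lem:dense}
For all sufficiently small $\rho>0$ the following holds. Given $t\in\mathbb{R}^d$ and integers $m,h$ with $1\leq h\leq1/\rho$, there is an integer $n\equiv m\pmod h$ with $m<n\leq m+\rho^{-D}$ and $\|n\theta_j-t_j\|\leq\rho$ for all $j$.
\end{lemma}

\begin{proof}
Let $s=\lceil\rho^{-3}\rceil$, and consider
\[
f(x)=\prod_{j=1}^d\cos^{2s}(x_j/2)=\sum_{b\in\{-s,\dots,s\}^d}c_b\,e^{i\,b\cdot x} \enspace .
\]
The $c_b$ are non-negative and sum to $1$. The largest is $c_0$, so $c_0\geq(2s+1)^{-d}$, which is at least a constant multiple of $\rho^{3d}$.

Average $f(n\theta-t)$ over $n=m+h,\dots,m+Th$, where $T=\lfloor\rho^{1-D}\rfloor$. For $b\neq0$, summing a geometric series and applying Lemma~\ref{lem:baker} shows that the average of $e^{i\,b\cdot(n\theta-t)}$ has modulus at most
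\[
\frac{\pi}{T\,\|h\,b\cdot\theta\|}\;\leq\;\frac{\pi\,(dhs)^C}{T}\;=\;O(\rho^{D-1-4C})\;=\;O(\rho^{3d+1}) \enspace .
\]
Hence, for small $\rho$, one of these $n$ has $f(n\theta-t)\geq c_0/2$. On the other hand, if $\|x_j\|>\rho$ for some $j$, then $f(x)\leq\cos^{2s}(\rho/2)\leq e^{-1/(4\rho)}<c_0/2$.
\end{proof}

We shall also need a step that cannot be cut into smaller equal steps. For a positive integer $q$, write $\ang{q\alpha}=q\alpha-2\pi p$, and note that $|p|\leq q$. Call $q$ \emph{reduced} if $\gcd(p,q)=1$. Put $D'=2D^2+1$.

\begin{lemma}
\label{lem:reduced}
For all sufficiently small $\rho>0$ and all $t\in[-1,1]^d$, there is a reduced $q\leq\rho^{-D'}$ with $|\ang{q\theta_j}-t_j|\leq\rho$ for all $j$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:dense} gives a positive $q_1\leq\rho^{-2D}$ with $\|q_1\theta_j\|\leq\rho^2$ for all $j$. Apply it again, with precision $\rho^{2D}$, with $m=1$ and with $h=q_1$. This gives a positive $q_0\leq1+\rho^{-2D^2}$, coprime to $q_1$, with $\|q_0\theta_j-t_j\|\leq\rho^2$ for all $j$. Write $\ang{q_i\alpha}=q_i\alpha-2\pi p_i$ for $i=0,1$.

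For each integer $1\leq l\leq\rho^{-1/2}$, the number $q=q_0+lq_1$ satisfies the required inequalities. Also $\ang{q\alpha}=\ang{q_0\alpha}+l\ang{q_1\alpha}$, so the integer associated with $q$ is $p=p_0+lp_1$. Any common divisor of $p$ and $q$ divides
\[
G=|qp_1-pq_1|=|q_0p_1-p_0q_1| \enspace ,
\]
which does not depend on $l$. If $G$ were $0$, then $q_1$ would divide $p_1$, giving $\|\alpha\|\leq|\alpha-2\pi p_1/q_1|\leq\rho^2$. This is false for small $\rho$. So $1\leq G\leq2q_0q_1$, and it suffices to make $q$ coprime to $G$.

Let $\omega$ be the number of primes dividing $G$. As $\gcd(q_0,q_1)=1$, each of them divides $q_0+lq_1$ for at most one residue class of $l$ modulo that prime. By inclusion--exclusion, at least $X2^{-\omega}-2^\omega$ of the integers $l\in[1,X]$ avoid all these classes. Thus some $l\leq4^\omega+1$ does. Now $2^\omega$ is at most the number of divisors of $G$, which is $O(G^\eta)$ for every $\eta>0$~\cite[Theorem~315]{HW}. Since $G$ is bounded by a fixed power of $1/\rho$, we have $4^\omega+1\leq\rho^{-1/2}$ for small $\rho$.
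\end{proof}

\subsection{The construction}

The state of the system at time $n$ is
\[
\big(n,\ 1,\ \cos n\theta_1,\ \sin n\theta_1,\ \dots,\ \cos n\theta_d,\ \sin n\theta_d\big)\in\mathbb{Q}^{2k+8} \enspace .
\]
Its matrix is block diagonal, with one block $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $d$ rational rotations. Define the integers
\begin{align*}
K&=g+3, & L&=D'(K+2)+1, & E&=CL+1,\\
B&=D(E+1), & W&=3BC, & R&=2D(W+1)+2 \enspace .
\end{align*}
They satisfy $4\leq K<L<E<B<W$ and $W+2\leq R/2$. For $n\geq1$, put $\eps_n=n^{-1/R}$.

An angle is not a semialgebraic function of its sine and cosine, so we use an approximation. Let $A$ be the Taylor series of $\arcsin$ at $0$, truncated after degree $W+1$. It has rational coefficients. The \emph{reading} of the $j$th rotation is
\[
v_j(n)=\begin{cases}A(\sin n\theta_j)&\text{if $\cos n\theta_j>0$}\\ 1&\text{otherwise.}\end{cases}
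\]
We write $v_\alpha,v_\beta,v_\tau$ for the last three readings.

\begin{definition}
Let $N$ be a large integer, to be fixed in Section~\ref{sec:correct}. The following predicates are false at time $0$, and hold at a time $n\geq1$ under the stated conditions. Here $\lambda\in\{1,2\}$ and $1\leq j\leq k$.
\begin{align*}
\pr{Tick}&: & &|v_\tau(n)|\leq\eps_n^E\\
\pr{Tube}_\lambda&: & &|v_\alpha(n)|\leq\lambda\eps_n \ \text{ and }\ |v_\beta(n)-\eps_nv_\alpha(n)|\leq\lambda\eps_n^W\\
\pr{Visit}&: & &n\geq N,\ \ \pr{Tube}_1,\ \ \neg\pr{Tick},\ \text{ and }\ |v_1(n)|,\dots,|v_k(n)|\leq\eps_n\\
\pr{Quiet}&: & &\neg\pr{Tube}_2\ \text{ and }\ \neg\pr{Tick}\\
\pr{Zero}_j&: & &|v_j(n)|\leq\eps_n^K\\
\pr{One}_j&: & &|v_j(n)-\eps_n^2|\leq\eps_n^K\\
\pr{Root}&: & &\big|P\big(v_1(n)/\eps_n^2,\dots,v_k(n)/\eps_n^2\big)\big|\leq\tfrac12
\end{align*}
\end{definition}

These are indeed predicates, by quantifier elimination, since $\eps_n$ is the unique positive solution of $n\eps^R=1$. Note that $\pr{Visit}$ and $\pr{Quiet}$ exclude each other.

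\begin{definition}
Write $\pr{Next}\,\phi$ for $\X\big(\pr{Quiet}\U(\pr{Visit}\wedge\phi)\big)$. For $e\geq1$, define:
\begin{align*}
\pr{End}_j&=\pr{Visit}\wedge\pr{One}_j\wedge\pr{Next}\,\pr{Zero}_j\\
\Psi_e&=\pr{Visit}\wedge\pr{Root}\wedge\pr{Next}^{e-1}\,\pr{End}_1\wedge\bigwedge_{j=2}^k\big((\pr{Visit}\vee\pr{Quiet})\U\pr{End}_j\big)\\
\Phi_e&=\pr{F}\,\Psi_e
\end{align*}
\end{definition}

A \emph{chain} of length $r\geq1$ is a sequence of times $n_0<\dots<n_r$ such that $\pr{Visit}$ holds at each $n_i$ and $\pr{Quiet}$ holds at every other time in $[n_0,n_r]$. It is a \emph{$j$-chain} if, in addition, $\pr{One}_j$ holds at $n_{r-1}$ and $\pr{Zero}_j$ holds at $n_r$. Thus $\Psi_e$ holds at $n_0$ exactly when $\pr{Root}$ holds at $n_0$, a $1$-chain of length $e$ starts at $n_0$, and for each $j\geq2$ a $j$-chain of some length starts at $n_0$.

\subsection{A simple example}

Take $k=2$ and $P=x_1-x_2^2$, so that $\Gamma$ is the set of positive squares. The formula $\Psi_4$ is witnessed by a chain with the following approximate readings.
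\[
\begin{array}{l|ccccc}
\text{time}&n_0&n_0+q&n_0+2q&n_0+3q&n_0+4q\\ \hline
v_1/\eps^2&4&3&2&1&0\\
v_2/\eps^2&2&1&0&-1&-2\\
\text{predicate used}&\pr{Root}&\pr{One}_2&\pr{Zero}_2&\pr{One}_1&\pr{Zero}_1
\end{array}
\]
There are also times at which the two readings are close to $5$ and $\sqrt5$ units, and $\pr{Root}$ holds at these too. They do not satisfy $\Psi_5$, because equal steps of one unit do not lead from $\sqrt5$ to $0$.

\subsection{Correctness of the construction}
\label{sec:correct}

Theorem~\ref{thm:main} is an immediate consequence of the following statement.

\begin{theorem}
\label{thm:correct}
If $N$ is sufficiently large then, for every $e\geq1$, the following are equivalent.
\begin{enumerate}
\item $e\in\Gamma$.
\item $\Psi_e$ holds at some time.
\item $\Psi_e$ holds at infinitely many times.
\end{enumerate}
\end{theorem}

We begin with some estimates. Until further notice, the constants in $O(\cdot)$, and the meaning of ``small'' and ``large'', depend only on $P$, $g$ and the rotations. In particular they do not depend on $e$ or $N$.

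For a small real $\eps>0$, the \emph{$\eps$-window} is the set of integers $n$ with $\eps^{-R}\leq n\leq\eps^{-R}+\eps^{-R/2}$. Since $R/2\geq W+2$,
\begin{equation}
\label{eq:slow}
\eps_n\leq\eps \quad\text{and}\quad \eps_n=\eps\,\big(1+O(\eps^{W+2})\big)\qquad\text{for $n$ in the $\eps$-window.}
\end{equation}
Next, small angles are read accurately:
\begin{equation}
\label{eq:read}
\text{if }\ \|n\theta_j\|\leq3\eps\ \text{ or }\ |v_j(n)|\leq3\eps,\quad\text{then}\quad v_j(n)=\ang{n\theta_j}+O(\eps^{W+2}) \enspace .
\end{equation}
Indeed, $A$ is odd, has non-negative coefficients and has linear term $y$, so $|A(y)|\geq|y|$. Either hypothesis therefore gives $\cos n\theta_j>0$ and $|\sin n\theta_j|\leq3\eps$, and Taylor's theorem applies.

Write $z(n)=(\ang{n\alpha},\ang{n\beta})$, and consider the convex sets
\[
\Omega_\lambda=\{(x,y)\in\mathbb{R}^2 \mid |x|\leq\lambda\eps,\ |y-\eps x|\leq\lambda\eps^W\} \enspace .
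\]
For small $\eps$ and $n$ in the $\eps$-window, (\ref{eq:slow}) and (\ref{eq:read}) give
\begin{equation}
\label{eq:sandwich}
z(n)\in\Omega_{1/2}\ \Longrightarrow\ \pr{Tube}_1\text{ at }n\ \Longrightarrow\ z(n)\in\Omega_{3/2}\ \Longrightarrow\ \pr{Tube}_2\text{ at }n\ \Longrightarrow\ z(n)\in\Omega_3 \enspace .
\end{equation}
Call a positive integer $q$ \emph{$\eps$-flat} if $q\leq\eps^{-B}$ and $z(q)\in\Omega_4$.

\begin{lemma}
\label{lem:flat}
If $\eps$ is small and $q,q'$ are $\eps$-flat, then $z(q)/q=z(q')/q'$. If moreover $q$ is reduced, then $q$ divides $q'$.
\end{lemma}

\begin{proof}
Write $z(q)=(x,y)=(q\alpha-2\pi p,\ q\beta-2\pi s)$, where $|p|,|s|\leq q$, and use primed letters for $q'$. Flatness gives
\[
|xy'-x'y|=|x(y'-\eps x')-x'(y-\eps x)|\leq32\,\eps^{W+1} \enspace .
\]
When this determinant is expanded, the terms in $\alpha\beta$ cancel:
\[
xy'-x'y=2\pi\,\big((q's-qs')\,\alpha+(qp'-q'p)\,\beta+2\pi\,(ps'-p's)\big) \enspace .
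\]
Put $b_1=q's-qs'$ and $b_2=qp'-q'p$. For small $\eps$ we obtain
\[
\|b_1\alpha+b_2\beta\|<\eps^W=(\eps^{-3B})^{-C} \qquad\text{and}\qquad |b_1|+|b_2|\leq4\eps^{-2B}\leq\eps^{-3B} \enspace .
\]
Lemma~\ref{lem:baker} forces $b_1=b_2=0$. Thus $p/q=p'/q'$ and $s/q=s'/q'$, which gives both claims.
\end{proof}

\begin{lemma}
\label{lem:progression}
Let $n_0<\dots<n_r$ be a chain with $n_0$ large, and put $\eps=\eps_{n_0}$. Then the chain lies in the $\eps$-window and is an arithmetic progression.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dense} with $\rho=\eps^{E+1}$, some $n\in(n_0,n_0+\eps^{-B}]$ has $\|n\tau\|\leq\eps^{E+1}$. This $n$ lies in the $\eps$-window, so it satisfies $\pr{Tick}$, by (\ref{eq:slow}) and (\ref{eq:read}). No time in $[n_0,n_r]$ satisfies $\pr{Tick}$. Hence $n_r-n_0\leq\eps^{-B}$, and the chain lies in the window.

By (\ref{eq:sandwich}), every $z(n_i)$ is in $\Omega_{3/2}$. Consider a gap $q=n_{i+1}-n_i$. The vector $z(n_{i+1})-z(n_i)$ lies in $\Omega_3$ and is congruent to $z(q)$ modulo $2\pi$, so it equals $z(q)$. Thus every gap is $\eps$-flat.

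Suppose that some other gap $q'$ is smaller than $q$. By Lemma~\ref{lem:flat},
\[
z(n_i)+z(q')=\Big(1-\frac{q'}{q}\Big)\,z(n_i)+\frac{q'}{q}\,z(n_{i+1}) \enspace .
\]
By convexity this point lies in $\Omega_{3/2}$. It is congruent to $z(n_i+q')$, and hence equal to it. By (\ref{eq:sandwich}), $\pr{Tube}_2$ holds at $n_i+q'$. But this time lies strictly between $n_i$ and $n_{i+1}$, so it satisfies $\pr{Quiet}$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:count}
Let $n_0<\dots<n_r$ be a $j$-chain with $n_0$ large, and put $\eps=\eps_{n_0}$. Then $r=O(1/\eps)$ and $v_j(n_0)/\eps^2=r+O(\eps^g)$.
\end{lemma}

\begin{proof}
Since each $n_i$ satisfies $\pr{Visit}$, (\ref{eq:read}) gives $\|n_i\theta_j\|\leq2\eps$. By Lemma~\ref{lem:progression}, the differences $\ang{n_i\theta_j}-\ang{n_{i+1}\theta_j}$ are congruent to each other modulo $2\pi$. Being small, they are all equal to one number $\Delta$. From $\pr{Zero}_j$ and $\pr{One}_j$, using (\ref{eq:slow}) and (\ref{eq:read}), we get $\ang{n_r\theta_j}=O(\eps^K)$ and $\Delta=\eps^2+O(\eps^K)$. As $r\geq1$, it follows that
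\[
v_j(n_0)=\ang{n_r\theta_j}+r\Delta+O(\eps^{W+2})=r\,\big(\eps^2+O(\eps^K)\big) \enspace .
\]
Since $|v_j(n_0)|\leq\eps$, we have $r=O(1/\eps)$. Hence $v_j(n_0)/\eps^2=r+O(\eps^{K-3})$, and $K-3=g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
It is trivial that 3 implies 2.

We show that 2 implies 1. Let $\Psi_e$ hold at $n_0$, so that $n_0\geq N$, and put $\eps=\eps_{n_0}$. For each $j$, let $a_j\geq1$ be the length of a $j$-chain starting at $n_0$, with $a_1=e$. Put $x_j=v_j(n_0)/\eps^2$. By Lemma~\ref{lem:count}, the vectors $a$ and $x$ have size $O(1/\eps)$ and differ by $O(\eps^g)$. On the segment between them, the gradient of $P$ is $O(\eps^{1-g})$. Since $\pr{Root}$ holds at $n_0$,
\[
|P(a)|\leq|P(x)|+O(\eps)\leq\tfrac12+O(\eps) \enspace .
\]
We now fix $N$, so large that the preceding lemmas apply to every $n_0\geq N$, and that this bound is less than $1$. The choice does not involve $e$. The integer $P(a)$ is then $0$, and $e\in\Gamma$ by (\ref{eq:dioph}).

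It remains to show that 1 implies 3. Let $P(a)=0$, where the $a_j$ are positive integers and $a_1=e$, and put $r=\max_j a_j$. For every sufficiently small $\delta>0$ we find a time at which $\Psi_e$ holds, and this time tends to infinity as $\delta\to0$. From here on, constants may depend on $a$ and $N$.

\emph{The step and the scale.} Lemma~\ref{lem:reduced}, with $\rho=\delta^{K+2}$, gives a reduced $q\leq\delta^{-D'(K+2)}$ such that
\[
\ang{q\theta_j}=-\delta^2+O(\delta^{K+2})\quad(j\leq k),\qquad
\ang{q\alpha}=\delta^2+O(\delta^{K+2}),\qquad
\ang{q\beta}=\delta^3+O(\delta^{K+2}) \enspace .
\]
We choose the scale at which the tube points along $z(q)$, namely
\[
\eps=\ang{q\beta}/\ang{q\alpha}=\delta+O(\delta^K) \enspace .
\]
Then $\ang{q\theta_j}=-\eps^2+O(\eps^{K+1})$ for $j\leq k$. For small $\delta$ we also have $rq+1\leq\eps^{-L}$. Since $\ang{q\alpha}=O(\eps^2)$ and $\ang{q\beta}-\eps\ang{q\alpha}=0$, the number $q$ is $\eps$-flat.

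\emph{The starting time.} Apply Lemma~\ref{lem:dense} with $m=\lceil\eps^{-R}\rceil$, $h=1$ and $\rho=\eps^{W+1}$. It gives $n_0\in(m,m+\eps^{-D(W+1)}]$ such that each of
\[
\|n_0\theta_j-a_j\eps^2\|\quad(j\leq k),\qquad\|n_0\alpha\|,\qquad\|n_0\beta\|,\qquad\|n_0\tau-\tau\|
\]
is at most $\eps^{W+1}$. Put $n_i=n_0+iq$ for $0\leq i\leq r$. Since $L\leq D(W+1)=R/2-1$, all times in $[n_0,n_r]$ lie in the $\eps$-window. For small $\delta$ they are at least $N$. We verify that $n_0,\dots,n_r$ is a chain.

\emph{There are no ticks.} A time in $[n_0,n_r]$ has the form $n=n_0+t-1$ with $1\leq t\leq\eps^{-L}$. By Lemma~\ref{lem:baker},
\[
\|n\tau\|\;\geq\;\|t\tau\|-\eps^{W+1}\;\geq\;\eps^{E-1}-\eps^{W+1} \enspace .
\]
If $\pr{Tick}$ held at $n$, then (\ref{eq:read}) would give $\|n\tau\|=O(\eps^E)$. For small $\delta$ these bounds are incompatible.

\emph{Each $n_i$ is a visit.} We have $z(n_i)=z(n_0)+i\,z(q)$. This point $(x,y)$ has $x=O(\eps^2)$ and $y-\eps x=O(\eps^{W+1})$, so it lies in $\Omega_{1/2}$. By (\ref{eq:sandwich}), $\pr{Tube}_1$ holds at $n_i$. For $j\leq k$, the choices of $q$ and $n_0$, with (\ref{eq:slow}) and (\ref{eq:read}), give
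\begin{equation}
\label{eq:values}
v_j(n_i)=(a_j-i)\,\eps_{n_i}^2+O(\eps^{K+1}) \enspace .
\end{equation}
In particular $|v_j(n_i)|\leq\eps_{n_i}$. Thus $\pr{Visit}$ holds at $n_i$.

\emph{The other times are quiet.} Suppose that $\pr{Tube}_2$ holds at $n\in(n_0,n_r]$. Then $z(n)\in\Omega_3$ by (\ref{eq:sandwich}), so $z(n-n_0)=z(n)-z(n_0)\in\Omega_4$. Also $n-n_0\leq\eps^{-L}\leq\eps^{-B}$. Thus $n-n_0$ is $\eps$-flat. Since $q$ is reduced, Lemma~\ref{lem:flat} shows that $q$ divides $n-n_0$, so $n$ is one of the $n_i$. Every other time in $[n_0,n_r]$ therefore satisfies $\pr{Quiet}$.

So we have a chain. By (\ref{eq:values}), $\pr{One}_j$ holds at $n_{a_j-1}$ and $\pr{Zero}_j$ holds at $n_{a_j}$, which makes $n_0,\dots,n_{a_j}$ a $j$-chain of length $a_j$. Finally, (\ref{eq:values}) shows that the arguments of $P$ at time $n_0$ tend to $a$ as $\delta\to0$. Since $P(a)=0$, the predicate $\pr{Root}$ holds at $n_0$ for small $\delta$. Hence $\Psi_e$ holds at $n_0$, and $n_0\geq\eps^{-R}$ tends to infinity.
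\end{proof}

\subsection{Comparison}

By the third clause of Theorem~\ref{thm:correct}, we may replace $\Phi_e$ with $\pr{G}\pr{F}\,\Psi_e$, which expresses a prefix-independent property. As recalled in Section~\ref{sec:lds}, such properties are decidable for diagonalisable matrices, with arbitrary predicates and in every dimension. Our matrix fails to be diagonalisable only because of one Jordan block of size two. The hypothesis of that decidability theorem thus cannot be relaxed to allow even one such block.

The result also differs in kind from reductions from the Skolem and Positivity problems. Each instance of those problems is a single question about a single system, so its answer could be built into an algorithm for that system. For the system above, no finite amount of such advice suffices.

\section{Finite Markov chains}
\label{sec:markov}

A finite Markov chain can be viewed as a deterministic system acting on probability distributions. Temporal logics for this view, whose atomic propositions compare the current probability of a state with a constant, are studied in~\cite{BRS06,AAGT15}.

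\begin{definition}
Let $T$ be a rational stochastic matrix, let $s,t$ be states, and let $c$ be a rational. The \emph{trajectory theory} of $(T,s,t,c)$ is the set of \LTL\ formulas, in one letter $p$, that hold at time $0$ when $p$ is interpreted as $\{n\mid T^n(s,t)>c\}$.
\end{definition}

The passage from recurrences to stochastic matrices in the next proof is well known. It goes back to Turakainen~\cite{Tur69}, and is applied to the Skolem and Positivity problems in~\cite{AAOW15}.

\begin{theorem}
\label{thm:markov}
There are an $m\times m$ stochastic matrix $T$ with positive rational entries, and states $s,t$, such that the trajectory theory of $(T,s,t,1/m)$ is undecidable.
\end{theorem}

\begin{proof}
Take $u$ from Corollary~\ref{cor:lrs}, and write $u_n=a^\top M^nb$ using a companion matrix $M$. With $\mathbf{1}$ denoting the all-ones column, put
\[
Y=\begin{pmatrix}0&a^\top M&a^\top Mb\\0&M&Mb\\0&0&0\end{pmatrix},
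\qquad
Z=\begin{pmatrix}0&0&0\\-Y\mathbf{1}&Y&0\\ \mathbf{1}^\top Y\mathbf{1}&-\mathbf{1}^\top Y&0\end{pmatrix} \enspace .
\]
For $n\geq1$, the top right entry of $Y^n$ is $u_n$, and the middle block of $Z^n$ is $Y^n$. So there are indices $s\neq t$ with $Z^n(s,t)=u_n$ for all $n\geq1$.

Let $m$ be the size of $Z$, and let $J$ be the $m\times m$ matrix with all entries $1/m$. The rows and columns of $Z$ sum to zero, so $JZ=ZJ=0$. For a small rational $\eta>0$, the matrix $T=J+\eta Z$ is positive and stochastic, and $T^n=J+\eta^nZ^n$ for $n\geq1$. Thus $T^n(s,t)>1/m$ if and only if $u_n>0$. This is also true for $n=0$, where both sides are false. The trajectory theory is therefore the sign theory of $u$.
\end{proof}

\section{Encoding trajectories in \PCTL}

\subsection{Summary of \PCTL\ over one counter}

\begin{definition}
A \emph{probabilistic one-counter automaton} has a finite set $Q$ of control states. Each control state has a rational distribution on $Q\times\{-1,0,1\}$, used when the counter is positive, and one on $Q\times\{0,1\}$, used when it is zero. These give the next control state and the change in the counter, and so define a Markov chain on $Q\times\mathbb{N}$.
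\end{definition}

We need only the following fragment of \PCTL, in which $q$ ranges over control states and $c$ over rationals:
\[
\phi \, ::= \, \mathrm{true}\mid q\mid\neg\phi\mid\phi\vee\phi\mid\PP_{>c}(\X\phi)\mid\PP_{>c}(\phi\U\phi) \enspace .
\]
A configuration satisfies $q$ if that is its control state. It satisfies $\PP_{>c}(\psi)$ if the paths from it that satisfy $\psi$ have probability greater than $c$.

\subsection{The encoding}

Take $T,s,t,m$ from Theorem~\ref{thm:markov}. The automaton $\mathcal{A}$ has as control states the states of $T$, together with $\pr{up}$, $\pr{yes}$ and $\pr{no}$. Its transitions are as follows.
\begin{itemize}
\item From $(\pr{up},n)$ it moves to $(\pr{up},n+1)$ or to $(s,n)$, each with probability $\frac12$.
\item From $(i,n)$, where $i$ is a state of $T$ and $n>0$, it moves to $(j,n-1)$ with probability $T(i,j)$.
\item From $(t,0)$ it moves to $(\pr{yes},0)$. From $(i,0)$, for any other state $i$ of $T$, it moves to $(\pr{no},0)$.
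\item Configurations with control state $\pr{yes}$ or $\pr{no}$ are absorbing.
\end{itemize}

\begin{definition}
The encoding $\Enc$, from \LTL\ formulas in the letter $p$ to \PCTL\ formulas, commutes with $\mathrm{true}$ and the Boolean connectives, and satisfies:
\begin{enumerate}
\item $\Enc(p)=\PP_{>0}\big(\X(\neg\pr{up}\wedge\PP_{>1/m}(\mathrm{true}\U\pr{yes}))\big)$,
\item $\Enc(\X\phi)=\PP_{>0}\big(\X(\pr{up}\wedge\Enc(\phi))\big)$,
\item $\Enc(\phi\U\psi)=\PP_{>0}\big((\pr{up}\wedge\Enc(\phi))\U(\pr{up}\wedge\Enc(\psi))\big)$.
\end{enumerate}
\end{definition}

\begin{theorem}
It is undecidable whether the configuration $(\pr{up},0)$ of the fixed automaton $\mathcal{A}$ satisfies a given \PCTL\ formula. This holds even if $\PP_{>1/m}(\mathrm{true}\U\pr{yes})$ is the only subformula allowed to have a non-zero threshold.
\end{theorem}

\begin{proof}
We show by induction on $\phi$ that $(\pr{up},n)$ satisfies $\Enc(\phi)$ if and only if $\phi$ holds at time $n$ of the trajectory. The result then follows from Theorem~\ref{thm:markov}.

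Let $w_n(i)$ be the probability of reaching $\pr{yes}$ from $(i,n)$. Then $w_0$ is the indicator vector of $t$, and $w_{n+1}=Tw_n$. Hence $w_n(s)=T^n(s,t)$. The only successor of $(\pr{up},n)$ that satisfies $\neg\pr{up}$ is $(s,n)$, which settles the case of $p$. The Boolean cases are immediate. For the temporal operators, note that the finite paths from $(\pr{up},n)$ that stay in $\pr{up}$ are exactly the paths $(\pr{up},n),(\pr{up},n+1),\dots,(\pr{up},n')$, and that each has positive probability. Clauses 2 and 3 therefore reproduce the meanings of $\X$ and $\U$.
\end{proof}

The translation of \PCTL\ into the {\L}ukasiewicz modal $\mu$-calculus in~\cite[Section~5]{MS} is valid over infinite systems. It turns our one quantitative subformula into a formula equivalent to $\PP_{>1/m}(\mu X.\,\pr{yes}\sqcup\Diamond X)$, and the until operators above it into Boolean-valued fixed points. Thus one threshold, applied to one linear fixed point, is enough to prevent the model-checking algorithms of~\cite{MS} from extending to a counter.

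\section{Related and future work}

The closest undecidability result that we know of is due to Karimov, Kelmendi, Ouaknine and Worrell~\cite{KKOW25}. They reduce Hilbert's tenth problem to a question about repeated visits of a linear orbit to a target. There the starting point ranges over a semialgebraic set, and so can hold the unknowns. With a single starting point, the orbit has to produce the candidate solutions itself, and this is the purpose of the turning tube. Undecidability is also known for logics that do arithmetic on several times at once, such as Presburger arithmetic extended with the sine function~\cite{BH24}. In Corollary~\ref{cor:lrs}, times are related only by their order.

Several of our ingredients have earlier sources. Ouaknine and Worrell~\cite{OW14} use repeated eigenvalues to define shrinking targets for a rotation, in their hardness result for Positivity at order six. Almagor et al.~\cite{AKKOW21} show that the sign pattern of a sequence with repeated characteristic roots need not be almost periodic. Baker's theorem is a standard tool in this subject, usually for proving decidability. Showing that lattice points in a thin region are collinear, because a determinant is too small to be non-zero, is a classical method of Diophantine geometry; see, e.g., \cite{BP89}.

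Some natural questions remain. The word of a linear dynamical system is computable, so acceptance by a deterministic Muller automaton is a Boolean combination of $\Pi^0_2$ statements. The Turing degree of the model-checking problem therefore lies between $\mathbf{0}'$ and $\mathbf{0}''$, and we have not determined it. Nor have we tried to make the sequence of Corollary~\ref{cor:lrs} small. Its order depends on Baker's constant, and is enormous.

Finally, our method does not reach two important fragments. For diagonalisable systems, model checking reduces to the Positivity problem for sequences without repeated characteristic roots~\cite{KKNOW23}, and the slowly varying scale $\eps_n$ is not available. For formulas of the form $\pr{F}\,p$, which include the Skolem and Positivity problems, there is no way to speak of a chain. It would be interesting to know how few nested temporal operators are needed for undecidability.

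\end{document}
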